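\documentclass[12pt,oneside]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}

\title{Density of Morse--Smale flows on surfaces beyond the $\mathcal C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A vector field on a closed surface is Morse--Smale if it has no saddle connections and its non-wandering set consists of finitely many singularities and closed orbits, all hyperbolic. Peixoto showed that these vector fields are $\mathcal C^r$ dense on orientable surfaces, and Pugh showed that they are $\mathcal C^1$ dense on all surfaces. In this paper we prove that they are dense on every closed surface, orientable or not, in the finer topology which controls the derivative with modulus of continuity $\exp(-\sqrt{\log(1/s)})$. We obtain this from a closing lemma in the same topology, valid for all smooth vector fields with hyperbolic singularities.
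\end{abstract}

\maketitle

\section{Introduction}

The recurrence of a flow on a surface can be studied through its return mapping to a transverse segment. For the Cherry flow on the torus this leads to a circle mapping with a flat interval or, after reversing time, to an injective mapping with two increasing branches and a gap in its range, see \cite{MSMM, GJSTV, GC}. Renormalization gives a precise picture of these mappings. In particular, Clark and Gouveia \cite{CG} proved that the topological class of an infinitely renormalizable $\mathcal C^4$ dissipative gap mapping is a $\mathcal C^1$ hypersurface. So the non-trivial recurrence of such a mapping is exceptional.

In this paper we ask whether non-trivial recurrence is exceptional for every flow on a surface. In general the return mapping has many branches, some of which reverse orientation. It has gaps in both its domain and its range, and its derivative may tend to zero at some saddles and to infinity at others. Peixoto \cite{Pe} proved that Morse--Smale vector fields are $\mathcal C^r$ dense on orientable surfaces, for every $r\geq 1$. The same is true on the projective plane, the Klein bottle \cite{Mar} and the torus with a cross-cap \cite{G78}. For the other non-orientable surfaces this is the Peixoto conjecture. The case $r=1$ follows from Pugh's closing lemma \cite{Pu1,Pu2}. To our knowledge, density has not been established on any of these surfaces for a topology that controls a modulus of continuity of the derivative.

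Our main result gives such a topology. Set
\[
\omega_*(s)=\exp\Big(-\sqrt{\log(1/s)}\Big)\quad\text{for } 0<s\leq 1/e,
\]
and $\omega_*(s)=1/e$ for $s\geq 1/e$. For a modulus of continuity $\omega$ and a vector field $Z$, let
\[
\|Z\|_{1,\omega}=\|Z\|_{\mathcal C^1}+\sup_{a\neq b}\frac{|DZ(a)-DZ(b)|}{\omega(|a-b|)},
\]
computed in a fixed finite atlas. Throughout, \emph{smooth} means $\mathcal C^\infty$, and surfaces are connected.

\begin{thmx}\label{thm:A}
Let $X$ be a smooth vector field on a closed surface, orientable or not. For every $\varepsilon>0$ there is a smooth Morse--Smale vector field $Y$ with $\|Y-X\|_{1,\omega_*}<\varepsilon$.
\end{thmx}

By smoothing, the conclusion also holds when $X$ is only $\mathcal C^{1+\alpha}$ for some $\alpha>0$. It follows that the topological class of a flow with non-trivial recurrence has empty interior in this topology. The modulus $\omega_*$ tends to zero faster than every power of $1/\log(1/s)$, and in particular it satisfies the Dini condition. It tends to zero more slowly than every power of $s$, so Theorem~\ref{thm:A} does not settle the Peixoto conjecture for any $r>1$.

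We deduce Theorem~\ref{thm:A} from a closing lemma. We say that a regular point $p$ of $X$ \emph{can be closed in} $\mathcal C^{1,\omega}$ if for every $\varepsilon>0$ there is a smooth vector field $Y$ with $\|Y-X\|_{1,\omega}<\varepsilon$ which has a closed orbit through $p$.

\begin{thmx}\label{thm:B}
Let $X$ be a smooth vector field on a closed surface, all of whose singularities are hyperbolic. Then every regular non-wandering point of $X$ can be closed in $\mathcal C^{1,\omega_*}$.
\end{thmx}

No assumption is made on the eigenvalues of the saddles or on the combinatorics of the return mapping, and wandering intervals are allowed. When the recurrent set is not too thin, the same proof reaches the H\"older topologies. By the \emph{dimension} of an ergodic measure $\mu$ of a return mapping we mean the almost sure value of $\liminf_{r\to0}\log\mu(B(x,r))/\log r$.

\begin{thmx}\label{thm:C}
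Let $X$ be as in Theorem~\ref{thm:B}. Let $\mu$ be an ergodic invariant probability measure of the return mapping to a transverse segment, of dimension $\delta>0$, and let $p$ be an interior point of the segment which lies in the support of $\mu$. Then $p$ can be closed in $\mathcal C^{1+\alpha}$, $\alpha>0$, in each of the following cases:
\begin{itemize}
\item $\alpha/\delta+\log_2(1+\alpha)<1$, which holds for instance for $\alpha=\delta/3$;
\item $\alpha<\delta$, and there are $C,\beta>0$ such that $\mu(A)\leq C|A|^\beta$ for all intervals $A$.
\end{itemize}
\end{thmx}

The $\mathcal C^r$ closing problem, $r\geq2$, is open even for flows on the torus, see the survey \cite{AZ}. The published positive results use \emph{twist} perturbations, which push all orbits crossing a transversal in the same direction. In this way Gutierrez \cite{G86,G00} treated flows on orientable surfaces with combinatorics of unbounded type, and Lloyd \cite{Ll} treated flows of bounded type on the torus with zero divergence at the saddles. On a non-orientable surface the effects of successive pushes may cancel, and recurrence can survive a family of twists \cite{GP1}. Gutierrez and Pires \cite{GP2} overcame this when the return mapping is a contraction, as it is for dissipative gap mappings. For limitations of twist perturbations in the presence of degenerate singularities, see \cite{G87,Ca}.

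Pugh's method does not depend on orientation. It replaces one push by many small pushes, each supported near a single passage of the orbit. In the $\mathcal C^1$ norm the size of the supports is irrelevant. In a finer norm small supports are expensive, so we need to compare the number of available passages with the distances between them. The difficulty is that return mappings do not have bounded geometry: already for gap mappings the renormalization intervals shrink super-exponentially \cite{GC,CG}.

We obtain the missing geometric bound from the assumption that closing is impossible. If no single push closes an orbit, then an interval of invariant measure $m$ has length at least $\exp(-\frac{9}{16}\log^2(1/m))$. This bound is used twice. It shows that the levels of a Rokhlin tower of height $n$ allow pushes of relative size about $n^{-3/4}$. It also keeps the tower far enough from the saddles for its total nonlinearity to be $O(\log^2 n)$. Together these estimates allow us to close an orbit.

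Several ingredients are classical. The idea of spreading a perturbation along an orbit is due to Pugh, and the use of an invariant measure to select a good return is due to Ma\~n\'e \cite{Man}. Rokhlin towers appear in connection with closing in \cite{Ca}, and distortion along disjoint intervals is estimated as in the theorems of Denjoy and Schwartz. What is new is the geometric bound and the way it feeds into the other estimates.

The paper is arranged as follows. In Section~\ref{sec:prelim} we describe the perturbations and the return mapping. In Section~\ref{sec:measure} we prove the geometric bound. Section~\ref{sec:tower} contains the key estimate and the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}. In Section~\ref{sec:density} we deduce Theorem~\ref{thm:A}.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:density}, $X$ is a smooth vector field with hyperbolic singularities on a closed surface $M$, its flow is $X_t$, and $p$ is a regular point.

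\subsection{Perturbations in a flow box}

A \emph{modulus} is a non-decreasing function $\omega:(0,\infty)\to(0,1]$ such that $\omega(0^+)=0$ and $\omega(s)/s$ is non-increasing. We will use $\omega_*$ and $\omega_\alpha(s)=\min\{s^\alpha,1\}$, $0<\alpha<1$. Since $\omega(Ks)\leq K\omega(s)$ for $K\geq1$, different atlases give equivalent norms $\|\cdot\|_{1,\omega}$. These norms are dominated by the $\mathcal C^2$ norm.

Let $\Sigma_0$ be a compact transverse segment through $p$. We identify it with $[-2,2]$, so that $p=0$, and we write $B(x,r)=(x-r,x+r)$. Fix $\tau>0$ so that $(t,x)\mapsto X_t(x)$ embeds $[0,\tau]\times\Sigma_0$ in $M$. In this flow box, $X=\partial_t$.

Fix a smooth function $a\geq0$ with support in $(0,\tau)$ and integral one. Fix also a smooth function $b$ with support in $(-1,1)$ which equals one on $[-1/4,1/4]$.

\begin{definition}\label{def:push}
Let $0<\kappa\leq1/4$. A \emph{$\kappa$-push} consists of an interval $B(z,d)\subset\Sigma_0$ and a point $w$ with
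\[
|w-z|\leq\kappa\, d\,\omega(d).
\]
Given finitely many $\kappa$-pushes $(B(z_k,d_k),w_k)$ with pairwise disjoint intervals, set
\[
v(x)=\sum_k (w_k-z_k)\,b\Big(\frac{x-z_k}{d_k}\Big).
\]
The associated \emph{$\kappa$-perturbation} $Y$ equals $\partial_t+a(t)v(x)\partial_x$ in the flow box and $X$ elsewhere. We say that $X$ is \emph{$\kappa$-closable} if some $\kappa$-perturbation, possibly $X$ itself, has a closed orbit which meets $\Sigma_0$.
\end{definition}

The passage of $Y$ through the box is the time-one map of $v$. Since $|w_k-z_k|\leq d_k/4$, the $Y$-orbit which enters at $z_k$ leaves along the $X$-orbit of $w_k$. Orbits which enter outside the intervals $B(z_k,d_k)$ are not affected during that passage.

\begin{lemma}\label{lem:norm}
There is a constant $C$, independent of $\kappa$ and of the pushes, such that every $\kappa$-perturbation satisfies $\|Y-X\|_{1,\omega}\leq C\kappa$.
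\end{lemma}

\begin{proof}
We have $|v|,|Dv|\leq C\kappa$ everywhere, and $|D^2v|\leq C\kappa\,\omega(d_k)/d_k$ on $B(z_k,d_k)$. If $x,y$ belong to the closure of this interval, then $|x-y|\leq2d_k$, and so
\[
|Dv(x)-Dv(y)|\leq C\kappa\,\frac{\omega(d_k)}{d_k}|x-y|\leq 2C\kappa\,\omega(|x-y|).
\]
The function $Dv$ vanishes outside these intervals and at their endpoints. Hence the same inequality, with twice the constant, holds for all $x,y$. The lemma follows, since $a$ is a fixed smooth function.
\end{proof}

\begin{lemma}\label{lem:reduction}
Fix a transverse arc through $p$. Suppose that for every sufficiently short segment $\Sigma_0$ of this arc, with $p$ in its interior, $X$ is $\kappa$-closable for all $\kappa\in(0,1/4]$. Then $p$ can be closed in $\mathcal C^{1,\omega}$.
\end{lemma}

\begin{proof}
Let $g_s$ be a smooth flow on $M$ which moves $p$ along the arc with non-zero speed. The operators $(g_s)_*$, $|s|\leq1$, are uniformly bounded for $\|\cdot\|_{1,\omega}$, and $(g_s)_*X\to X$ in $\mathcal C^2$ as $s\to0$. Given $\varepsilon>0$, choose $\Sigma_0$ so short that each of its points is sent to $p$ by some $g_s$ with $|s|\le 1$ and $\|(g_s)_*X-X\|_{1,\omega}<\varepsilon/2$. Let $Y$ be a $\kappa$-perturbation with a closed orbit meeting $\Sigma_0$. For one of these values of $s$, the field $(g_s)_*Y$ has a closed orbit through $p$. By Lemma~\ref{lem:norm}, it is $\varepsilon$-close to $X$ if $\kappa$ is small.
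\end{proof}

\subsection{The return mapping}

Let $\Sigma=[-1,1]\subset\Sigma_0$. Let $U_0$ be the open set of points $x\in(-1,1)$ whose forward orbit returns to $\Sigma$, and does so for the first time at a point $f(x)\in(-1,1)$. Then $f$ is an injective local diffeomorphism on $U_0$. We denote by $\gamma_x$ the open orbit arc from $x$ to $f(x)$. These arcs are pairwise disjoint.

Recall that the \emph{nonlinearity} $Ng=D\log|Dg|$ satisfies the chain rule
\begin{equation}\label{eq:chain}
N(g_2\circ g_1)=(Ng_2\circ g_1)\,Dg_1+Ng_1 .
\end{equation}
The next lemma is essentially classical, see \cite{Pe} and \cite[Chapter 4]{PdM}. We include a proof because we need the estimate (c).

\begin{lemma}\label{lem:return}
There are a finite set $S\subset\Sigma$, containing $\pm1$, and a constant $C$, such that $U=U_0\setminus S$ is a union of components of $\Sigma\setminus S$ and:
\begin{enumerate}
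\item[(a)] every point of $\Sigma\setminus S$ whose forward orbit returns to $\Sigma$ belongs to $U$;
\item[(b)] for $x\in U$, the arc $\gamma_x$ crosses $\Sigma_0$ at most $C$ times;
\item[(c)] for $x\in U$, we have $|Nf(x)|\leq C/\dist(x,S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose small, disjoint, closed neighbourhoods of the singularities, away from $\Sigma_0$. For a sink or a source take a disc with transverse boundary; no arc $\gamma_x$ enters it. For a saddle take a square $[-1,1]^2$ inside a smooth chart in which $X$ is a positive multiple of
\[
\xi\,\partial_\xi-\lambda(\xi,\zeta)\,\zeta\,\partial_\zeta,\qquad \lambda>0 .
\]
Let $K$ be the closure of the complement of these neighbourhoods. By compactness, there are finitely many compact transverse segments, disjoint from $\Sigma$, such that every orbit arc of duration one which starts in $K$ meets one of them.

Let $J$ be a component of $U_0$, and let $T$ be one of these segments or $\Sigma_0$. The number of points of $\gamma_x\cap T$ is finite. It is locally constant in $x\in J$, except where $\gamma_x$ contains an endpoint of $T$. As the arcs are disjoint, there are at most two such $x$. So this number is bounded on $J$. It follows that the time which $\gamma_x$ spends in $K$ is bounded on $J$.

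Let $c\neq\pm1$ be an endpoint of $J$. If the forward orbit of $c$ returns to $\Sigma$, then its first return is $\pm1$, because $c\notin U_0$. If it does not return, then the arcs $\gamma_x$ follow it for arbitrarily long times as $x\to c$. In this case it spends a bounded time in the interior of $K$ and does not tend to a sink. Hence it tends to a saddle, and $c$ is the last point of $\Sigma$ on a stable separatrix. There are finitely many points of either kind, so $U_0$ has finitely many components.

Let $S$ consist of $\pm1$, the points whose first return is $\pm1$, the endpoints of the components of $U_0$, and the points $x$ for which $\gamma_x$ contains a corner of a square. This set is finite, and (a) and (b) hold.

On a component of $U$, all the arcs cross the same sequence of sides of squares. So there $f$ is a finite composition of two kinds of transition maps. Transitions through $K$ take bounded time, and so they have bounded nonlinearity. The other transitions pass a saddle. By symmetry it suffices to consider the passage from $(\xi,1)$ to $(1,g(\xi))$, where $0<\xi<1$.

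In the coordinates $s=\log\xi$, $\sigma=\log\zeta$ the orbits solve $d\sigma/ds=-\Lambda(s,\sigma)$, where $\Lambda(s,\sigma)=\lambda(e^s,e^\sigma)$. Let $\sigma(s;s_0)$ be the solution which vanishes at $s=s_0<0$. Then
\[
\frac{\partial\sigma}{\partial s_0}(s;s_0)=\Lambda(s_0,0)\exp\Big(-\int_{s_0}^s\Lambda_\sigma\Big).
\]
Along this solution we have $|\Lambda_\sigma|+|\Lambda_{\sigma\sigma}|\leq Ce^{\sigma}\leq Ce^{-(\min\lambda)(s-s_0)}$. Thus $\partial\sigma/\partial s_0$ is bounded away from zero and infinity. Put $G(s_0)=\sigma(0;s_0)$. Then
\[
NG(s_0)=\frac{\Lambda_s(s_0,0)}{\Lambda(s_0,0)}+\Lambda_\sigma(s_0,0)-\int_{s_0}^0\Lambda_{\sigma\sigma}\frac{\partial\sigma}{\partial s_0}\,ds
\]
is bounded too. Since $g(\xi)=\exp G(\log\xi)$, we obtain
\[
|Ng(\xi)|=\frac{|DG-1+NG|}{\xi}\leq \frac C\xi .
\]

Consequently each factor $g:A\to g(A)$ of the composition satisfies $|Ng(x)|\leq C/\dist(x,\partial A)$. Such a map has bounded distortion on $B(x,\dist(x,\partial A)/2)$, and therefore
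\[
|Dg(x)|\dist(x,\partial A)\leq C'\dist(g(x),\partial g(A)).
\]
By \eqref{eq:chain}, a bound of the same form holds for the nonlinearity of the composition. This proves (c).
\end{proof}

From now on we regard $f$ as a mapping defined on $U$, and invariant measures are probability measures carried by $U$. Since $f$ is injective, an invariant measure satisfies $\mu(f(A))=\mu(A)$ for Borel sets $A\subset U$.

\section{The geometry of return mappings that cannot be closed}\label{sec:measure}

In this section we fix $\omega$, $\Sigma_0$ and $\kappa$, and we assume that \emph{$X$ is not $\kappa$-closable}. In particular, no closed orbit of $X$ meets $\Sigma_0$. Constants may depend on all of these choices. Define a sequence of scales by
\begin{equation}\label{eq:scales}
r_0=1,\qquad r_{j+1}=\frac\kappa8\,r_j\,\omega(r_j).
\end{equation}

\begin{lemma}\label{lem:count}
Let $x\in\Sigma$, and let $N_j$ be the number of times that a given compact orbit arc of $X$ crosses $B(x,r_j)$. Then $N_j\leq2^{-j}N_0+1$.
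\end{lemma}

\begin{proof}
Suppose that two consecutive crossings $y,y'$ of $B(x,r_j)$ both belong to $B(x,r_{j+1})$. Put $d=r_j/2$. Then $B(y',d)\subset B(x,r_j)\subset\Sigma_0$, and
\[
|y-y'|\leq2r_{j+1}\leq\kappa\,d\,\omega(d).
\]
So there is a $\kappa$-push on $B(y',d)$ which sends $y'$ to $y$. The arc from $y$ to $y'$ does not cross $B(x,r_j)$ in between, and hence the perturbed orbit of $y'$ is closed. This contradicts our assumption. Therefore $N_{j+1}\leq(N_j+1)/2$, and the lemma follows by induction.
\end{proof}

\begin{prop}\label{prop:measure}
There is a constant $C$ such that every ergodic invariant measure $\mu$ of $f$ satisfies
\begin{equation}\label{eq:measure}
\mu(B(x,r_j))\leq C2^{-j}\qquad\text{for all } x\in\Sigma,\ j\geq0 .
\end{equation}
In particular $\mu$ has no atoms. If $p$ is non-wandering, then such a measure exists.
\end{prop}

\begin{proof}
Consider an orbit segment $y,f(y),\dots,f^{T-1}(y)$ in $U$. By Lemma~\ref{lem:return}(b), the corresponding arc crosses $\Sigma_0$ at most $CT$ times. By Lemma~\ref{lem:count}, the uniform probability measure on the segment gives mass at most $C2^{-j}+1/T$ to $B(x,r_j)$. These intervals are open, so any weak limit of such measures, with $T\to\infty$, satisfies \eqref{eq:measure}. By Birkhoff's theorem, every ergodic measure is such a limit.

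Now suppose that $p=0$ is non-wandering. For each $j$, some orbit arc crosses $B(0,r_j)$ twice. By Lemma~\ref{lem:count}, this arc crosses $(-1,1)$ at least $2^j$ times. The crossings are distinct points, so at most $\#S$ of them belong to $S$. By Lemma~\ref{lem:return}(a), $U$ contains arbitrarily long orbit segments. Let $\nu$ be a weak limit of the corresponding measures. It satisfies \eqref{eq:measure}, so $\nu(S)=0$ and $\nu(U)=1$. Since $f$ is continuous on the open set $U$, the measure $\nu$ is invariant. We take $\mu$ to be one of its ergodic components.
\end{proof}

\begin{cor}\label{cor:length}
Let $\mu$ be an ergodic invariant measure. If $m>0$ is sufficiently small, then every interval $A\subset\Sigma$ with $\mu(A)\geq m$ satisfies
\begin{enumerate}
\item[(i)] $\log(1/|A|)\leq\frac9{16}\log^2(1/m)$, when $\omega=\omega_*$;
\item[(ii)] $\log(1/|A|)\leq Cm^{-\log_2(1+\alpha)}$, when $\omega=\omega_\alpha$.
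\end{enumerate}
\end{cor}

\begin{proof}
Let $j$ be minimal with $C2^{-j}<m$, where $C$ is the constant in \eqref{eq:measure}. Then $|A|\geq r_j$ and $j=\log_2(1/m)+O(1)$. Put $u_i=\log(1/r_i)$, and note that $u_i\to\infty$.

When $\omega=\omega_*$, we have $u_{i+1}\leq u_i+\sqrt{u_i}+C$ by \eqref{eq:scales}. Hence
\[
\sqrt{u_{i+1}}-\sqrt{u_i}\leq\frac12+\frac{C}{2\sqrt{u_i}}\qquad(i\geq1),
\]
and so $\sqrt{u_j}\leq(\frac12+o(1))j$. Since $1/(2\log2)<3/4$, this gives (i).

When $\omega=\omega_\alpha$, we have $u_{i+1}=(1+\alpha)u_i+\log(8/\kappa)$. So $u_j\leq C(1+\alpha)^j$, which gives (ii).
\end{proof}

\section{Perturbations along a tower}\label{sec:tower}

\subsection{Towers of definite measure}

Let $\mu$ be an ergodic invariant measure without atoms, and put $q=\#S+3$. A \emph{tower of height $n$} is a sequence of pairwise disjoint open intervals $I_k=f^k(I_0)\subset U$, $0\leq k<n$. The following construction is the usual one for interval exchange transformations.

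\begin{lemma}\label{lem:tower}
There are towers of arbitrarily large height $n$ with $\mu(I_0)\geq1/(qn)$.
\end{lemma}

\begin{proof}
Let $J\subset\Sigma$ be an open interval of small positive measure. Let $E$ be the set of $x\in J$ for which there is $k\geq0$ with $f^k(x)\in S\cup\partial J$ and $f^i(x)\notin J$ for $0<i\leq k$. Since $f$ is injective, each point of $S\cup\partial J$ accounts for at most one point of $E$. Thus $J\setminus E$ has at most $q$ components.

Let $I$ be a component of positive measure. Suppose that $f^k$ is defined on $I$, and that $f^i(I)\cap J=\emptyset$ for $0<i\leq k$. Then $f^k(I)$ is an interval of positive measure which avoids $S$, so it lies in $U$. Its image avoids $\partial J$, and so it is either contained in $J$ or disjoint from $J$. By Poincar\'e recurrence, there is a first $n(I)\geq1$ with $f^{n(I)}(I)\subset J$. By injectivity, $I$ is the base of a tower of height $n(I)$.

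By ergodicity, these towers cover a set of full measure. So one of them satisfies $n(I)\mu(I)\geq1/q$. Its height is at least $1/(q\mu(J))$, which is as large as we like.
\end{proof}

Given such a tower, let $m=\mu(I_0)$. Choose a closed interval $I'\subset I_0$ such that both components of $I_0\setminus I'$ have measure $m/5$. We call the two components of $I_k\setminus f^k(I')$ the \emph{margins} of level $k$. Every margin has measure
\begin{equation}\label{eq:margin}
\frac m5\geq\frac1{5qn}.
\end{equation}

\subsection{The key estimate}

\begin{prop}\label{prop:key}
Suppose that $X$ is not $\kappa$-closable. Then there is a constant $C$ with the following property. Let $\rho_0,\rho_1\in(0,1/e]$. If all margins of a tower have length at least $\rho_0$, and $n_1$ of its levels have both margins of length at least $\rho_1$, then
\[
n_1\,\omega(\rho_1)\leq C\log\frac1{\rho_0}\,\log\frac1{\rho_1}.
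\]
\end{prop}

\begin{proof}
We call a level \emph{good} if both of its margins have length at least $\rho_1$.

\smallskip
\noindent\emph{Step 1: choice of a return.}
The first return mapping to $I_0$ preserves the restriction of $\mu$, and $\mu(I')=\frac35\mu(I_0)$. So there is a point $x\in I'$ whose first return $x'=f^T(x)$ to $I_0$ also belongs to $I'$. We have $T\geq n$, and $x'\neq x$ because no closed orbit meets $\Sigma_0$. Moreover,
\begin{equation}\label{eq:avoid}
f^t(x)\notin I_0\cup\dots\cup I_{n-1}\qquad\text{for } n\leq t<T .
\end{equation}
Indeed, if $f^t(x)\in I_k$, then injectivity gives $f^{t-k}(x)\in I_0$, with $0<t-k<T$.

Let $L\subset I'$ be the closed interval with endpoints $x'$ and $x$, and let $L_k=f^k(L)$. We will move the orbit of $x'$ across these intervals until it joins the orbit of $x$.

\smallskip
\noindent\emph{Step 2: a block with bounded distortion.}
The intervals $L_k$ are pairwise disjoint, and their distance to $S$ is at least $\rho_0$. By Lemma~\ref{lem:return}(c), the partial sums
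\[
s_k=\sum_{i<k}\int_{L_i}|Nf|,\qquad 0\leq k<n,
\]
are at most $C\log(1/\rho_0)$. Group the levels according to the integer part of $s_k$. This gives at most $C_1\log(1/\rho_0)$ blocks of consecutive levels. We fix a block which contains at least
\begin{equation}\label{eq:block}
\frac{n_1}{C_1\log(1/\rho_0)}
\end{equation}
good levels. Let $k_0$ be its first level. Parametrize $L_{k_0}$ affinely by $\theta\in[0,1]$, with $\theta=0$ at $f^{k_0}(x')$. For each level $k$ of the block, composing with $f^{k-k_0}$ gives a diffeomorphism $g_k:[0,1]\to L_k$ with $g_k(0)=f^k(x')$ and $g_k(1)=f^k(x)$. It may preserve or reverse orientation. Since $s_k-s_{k_0}<1$, we have
\begin{equation}\label{eq:distortion}
e^{-1}|L_k|\leq|Dg_k|\leq e|L_k| .
\end{equation}

\smallskip
\noindent\emph{Step 3: the push at one level.}
Set
\[
\psi(\theta)=\max\big\{\rho_1,\min\{\theta,1-\theta\}\big\},\qquad
\eta=\kappa e^{-2}\omega(\rho_1),\qquad
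\Phi(\theta)=\min\{1,\theta+\eta\psi(\theta)\}.
\]
Let $k$ be a good level of the block. Given $\theta\in[0,1]$, put
\[
z=g_k(\theta),\qquad w=g_k(\Phi(\theta)),\qquad d=\dist(z,\partial I_k).
\]
Then $d\geq\rho_1$. By \eqref{eq:distortion}, we also have $d\geq e^{-1}|L_k|\min\{\theta,1-\theta\}$. As $|L_k|\leq2$, it follows that $d\geq e^{-1}|L_k|\psi(\theta)$. Hence
\[
|w-z|\leq e|L_k|\,\eta\,\psi(\theta)\leq\kappa\,d\,\omega(\rho_1)\leq\kappa\,d\,\omega(d).
\]
So there is a $\kappa$-push, supported in $I_k$, which changes the coordinate $\theta$ to $\Phi(\theta)$.

\smallskip
\noindent\emph{Step 4: the number of pushes.}
The function $\psi$ is $1$-Lipschitz and $\eta\leq1$, so $\psi\leq2\psi(\theta)$ on $[\theta,\Phi(\theta)]$. If $\Phi(\theta)<1$, then the integral of $1/\psi$ over this interval is therefore at least $\eta/2$. On the other hand,
\[
\int_0^1\frac{d\theta}{\psi(\theta)}=2+2\log\frac1{2\rho_1}\leq4\log\frac1{\rho_1}.
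\]
Thus $\Phi^\ell(0)=1$ for some
\begin{equation}\label{eq:steps}
\ell\leq1+\frac8\eta\log\frac1{\rho_1}.
\end{equation}

Suppose that the block contains good levels $k_1<\dots<k_\ell$. At level $k_i$ use the push of Step~3 with $\theta=\Phi^{i-1}(0)$. These pushes have disjoint supports, and so they define a $\kappa$-perturbation $Y$. Follow the $Y$-orbit of $x'$. It climbs the tower, and reaches level $k_1$ with coordinate $\theta=0$. Its coordinate does not change between pushes, and each push applies $\Phi$ to it. After the last push it runs along the $X$-orbit of $f^{k_\ell}(x)$. The remaining levels carry no pushes, and by \eqref{eq:avoid} the orbit then avoids the tower until it arrives at $f^T(x)=x'$. So the $Y$-orbit of $x'$ is closed, contrary to our assumption.

Hence the quantity \eqref{eq:block} is less than $\ell$. Together with \eqref{eq:steps}, this proves the proposition.
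\end{proof}

\subsection{The closing lemmas}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\omega=\omega_*$, and let $p$ be a regular non-wandering point. By Lemma~\ref{lem:reduction}, it is enough to reach a contradiction from the assumption that $X$ is not $\kappa$-closable, for some $\Sigma_0$ and $\kappa$.

Proposition~\ref{prop:measure} gives an ergodic measure without atoms, and Lemma~\ref{lem:tower} gives towers of arbitrarily large height $n$. By \eqref{eq:margin} and Corollary~\ref{cor:length}(i), for large $n$ all margins have length at least
\[
\rho=\exp\Big(-\frac9{16}\log^2(5qn)\Big).
\]
Observe that $\omega_*(\rho)=(5qn)^{-3/4}$. Applying Proposition~\ref{prop:key} with $\rho_0=\rho_1=\rho$ and $n_1=n$, we obtain
\[
n\,(5qn)^{-3/4}\leq C\log^4(5qn),
\]
which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
In both cases $\alpha<\delta\leq1$. Let $\omega=\omega_\alpha$, and take $\Sigma_0$ inside the given segment. Since $p$ is in the support of $\mu$, we have $\mu(\Sigma)>0$. The normalized restriction of $\mu$ to $\Sigma$ is an ergodic invariant measure of $f$, of dimension $\delta$ and without atoms. We denote it again by $\mu$. Suppose that $X$ is not $\kappa$-closable, and consider the towers of Lemma~\ref{lem:tower}.

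Let $0<\delta'<\delta$. There are $r_*>0$ and a set $G$, with $\mu(G)\geq1-1/(20q)$, such that $\mu(B(x,r))\leq r^{\delta'}$ for all $x\in G$ and $r\leq r_*$. By \eqref{eq:margin}, at most $n/4$ margins are disjoint from $G$. If a margin $A$ contains a point $x\in G$, then $A\subset B(x,|A|)$. So for large $n$ its length is at least
\[
\rho_1=(5qn)^{-1/\delta'}.
\]
Thus we can take $n_1\geq3n/4$ in Proposition~\ref{prop:key}, and we obtain
\begin{equation}\label{eq:holder}
n^{1-\alpha/\delta'}\leq C\log n\,\log\frac1{\rho_0},
\end{equation}
whenever $\rho_0\leq 1/e$ is a lower bound for the lengths of all margins.

By Corollary~\ref{cor:length}(ii), we can take $\log(1/\rho_0)\leq Cn^{\log_2(1+\alpha)}$. If $\mu(A)\leq C|A|^\beta$ for all intervals $A$, then we can take $\log(1/\rho_0)\leq C\log n$. In either case of the theorem, \eqref{eq:holder} fails when $\delta'$ is close to $\delta$ and $n$ is large. Now Lemma~\ref{lem:reduction} completes the proof.
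\end{proof}

\section{Density of Morse--Smale vector fields}\label{sec:density}

It is well known that a closing lemma implies density on surfaces, see \cite{Pu2,GP2}. We give an argument which uses Theorem~\ref{thm:B} only for smooth vector fields. We need the following standard facts, which hold on every closed surface, orientable or not; see \cite[Chapters 3 and 4]{PdM}.

\begin{enumerate}
\item[(F1)] A hyperbolic closed orbit persists under $\mathcal C^1$-small perturbations. Any closed orbit can be made hyperbolic, without moving it, by a $\mathcal C^\infty$-small perturbation.
\item[(F2)] Kupka--Smale vector fields are $\mathcal C^\infty$ dense. These are the vector fields with no saddle connections, all of whose singularities and closed orbits are hyperbolic.
\item[(F3)] A Kupka--Smale vector field whose only recurrent orbits are singularities and closed orbits is Morse--Smale.
\end{enumerate}

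We call a family of disjoint simple closed curves in $M$ \emph{reduced} if none of them bounds a disc and no two of them bound an annulus. An Euler characteristic count shows that the size of a reduced family is bounded in terms of $M$.

\begin{lemma}\label{lem:reduced}
Let $\Gamma$ be a reduced family of closed orbits of a vector field $Y$, and let $T$ be a transverse segment which meets none of them. If a closed orbit $\gamma$ crosses $T$ at least three times, then $\Gamma\cup\{\gamma\}$ is reduced.
\end{lemma}

\begin{proof}
Otherwise $\gamma$ bounds a disc $A$, or bounds an annulus $A$ together with a member of $\Gamma$. Take three points of $\gamma\cap T$ which are consecutive along $T$. One of the two arcs of $T$ between them lies in $A$, since $T$ crosses $\partial A$ at the middle point and meets $\partial A$ only in $\gamma$.

Orient $A$, and let $W$ be a nowhere vanishing vector field tangent to this arc. The frame $(Y,W)$ has constant orientation along the arc. Along $\gamma$, the frame formed by $Y$ and an inward vector also has constant orientation. But $W$ points into $A$ at one end of the arc and out of $A$ at the other. This is a contradiction.
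\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal U$ be the set of smooth vector fields $Y$ with $\|Y-X\|_{1,\omega_*}<\varepsilon$. Choose $Y\in\mathcal U$ and a reduced family $\Gamma$ of hyperbolic closed orbits of $Y$, possibly empty, so that $\#\Gamma$ is as large as possible. By (F1), the family continues to a reduced family of hyperbolic closed orbits for every vector field $\mathcal C^1$-close to $Y$. So by (F2) we may assume that $Y$ is Kupka--Smale.

Suppose that $Y$ has a recurrent point $p$ which is neither singular nor periodic. Let $T$ be a compact transverse segment, with $p$ in its interior, which meets no member of $\Gamma$. A compact arc of the orbit of $p$ crosses the interior of $T$ at three distinct points.

By Theorem~\ref{thm:B}, there is $Y'\in\mathcal U$, arbitrarily close to $Y$, with a closed orbit $\gamma$ through $p$. By (F1), we may assume that $\gamma$ is hyperbolic. If $Y'$ is close enough to $Y$, then $T$ is transverse to $Y'$ and is disjoint from the continuation $\Gamma'$ of $\Gamma$, and $\gamma$ crosses $T$ at least three times. By Lemma~\ref{lem:reduced}, the family $\Gamma'\cup\{\gamma\}$ is reduced. This contradicts the maximality of $\#\Gamma$.

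So the only recurrent orbits of $Y$ are singularities and closed orbits. By (F3), $Y$ is Morse--Smale.
\end{proof}

\end{document}
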